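\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[A Liouville theorem for the steady Boltzmann equation]{A Liouville theorem for the steady Boltzmann equation and unconditional decay of kinetic shock and boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the far field of steady planar flows of a hard-sphere gas, with no smallness assumption and no condition of any kind at spatial infinity. On a half-line, either the solution converges to a Maxwellian, or it is a heat conduction layer whose temperature grows like $x^{2/3}$ with the constant given by Fourier's law. The convergence is exponential unless the limit is sonic, and the second case is excluded when the velocity tails are Gaussian. On the whole line, every solution is a constant Maxwellian or an exponentially localized Lax shock profile. The main tools are a scale-invariant entropy production inequality and an anisotropic Povzner inequality.
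\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the global behavior of solutions of the steady planar Boltzmann equation
\begin{equation}\label{B}
\xi\,\partial_xF=Q(F,F),\qquad v=(\xi,v_\perp)\in\R\times\R^2,
\end{equation}
with the hard-sphere collision operator
\[
Q(F,F)=Q^+(F,F)-\nu_FF=\iint r\,(F'F'_*-FF_*)\,d\sigma\,dv_* .
\]
Here $r=|v-v_*|$, $v'=\frac12(v+v_*+r\sigma)$, $v'_*=\frac12(v+v_*-r\sigma)$, and $d\sigma$ is the uniform probability measure on $S^2$. Solutions on a half-line describe boundary layers. Solutions on the line give, after a Galilean transformation, all planar traveling waves.

Pogan and Zumbrun \cite{PZ1} treated \eqref{B} as an ill-posed dynamical system in $x$ and constructed local stable manifolds of its equilibria. They deduced that a layer of any amplitude decays exponentially, provided it is already known to converge, in $H^1$ with values in a Maxwellian-weighted space, to a noncharacteristic equilibrium. They asked how little must be assumed to force decay.

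Behind this lies a global question. The theory of shock and boundary layers starts from the postulate that the gas reaches equilibrium at infinity \cite{BGS}. The $H$-theorem alone does not justify this postulate. The entropy flux is monotone, but it has no sign and no evident lower bound. The conserved fluxes do not bound the density or the temperature. A priori, then, a solution could collapse to a cold beam, become arbitrarily dense or hot, or produce entropy forever. We show that, apart from steady heat conduction, none of this happens.

\subsection{Assumptions}
By a \emph{solution} on an interval $I$ we mean a measurable function $F$ on $I\times\R^3$ with the following two properties.

\medskip\noindent{\bf Hypothesis (H1)} $F$ is nonnegative and does not vanish almost everywhere. For almost every $v$, the function $F(\cdot,v)$ is locally absolutely continuous and satisfies \eqref{B}.

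\medskip\noindent{\bf Hypothesis (H2)} For each compact $I'\subset I$ there are $C,\alpha>0$ such that $F\le Ce^{-|v|^\alpha}$ on $I'\times\R^3$.

\medskip
The constants in (H2) may depend on $I'$ in an arbitrary way. The fluxes
\[
j=\int\xi F,\qquad P=\int\xi^2F>0,\qquad \tau=\int\xi v_\perp F,\qquad E=\int\xi|v|^2F
\]
of a solution are independent of $x$. We write $\rho$, $u=(u_1,u_\perp)$ and $T$ for its density, mean velocity and temperature.

A Maxwellian $M=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$ is \emph{sonic} if $u_1^2=\frac53T$. A Maxwellian with $j\neq0$ satisfies
\begin{equation}\label{RH}
\rho u_1=j,\qquad u_\perp=\tau/j,\qquad T=u_1(P/j-u_1),\qquad E/j-|u_\perp|^2=5Pu_1/j-4u_1^2 .
\end{equation}
So at most two Maxwellians share given fluxes with $j\ne0$, and a double root is sonic. Two distinct roots form a Rankine--Hugoniot pair. One state of the pair is supersonic, and the other is subsonic and has the larger specific entropy.

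\subsection{Results}
We begin with an inequality for functions of $v$ alone. Set
\[
N=\frac1\rho\iint rFF_*,\qquad
D=\frac1{4\rho}\iiint r\,(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}.
\]
These are the collision rate and the entropy production per unit mass.

\begin{theorem}\label{T1}
There are universal constants $C,\eps_0>0$ such that the following holds for every bounded, rapidly decaying $F(v)\ge0$ with $\rho=1$, $u=0$, $N=1$.
\begin{enumerate}
\item[(i)] $\int\jv F\,(|\log F|+\log\jv)\le C(1+D)$.
\item[(ii)] If $D\le\eps_0$, there is a Maxwellian $M$, with parameters in a fixed compact set, such that
\[
\int\jv(\sqrt F-\sqrt M)^2+\int_{\{F>C\}}\jv F\log F\le CD .
\]
\end{enumerate}
\end{theorem}

The normalization can always be achieved by translation and scaling. No bound on the entropy or on higher moments is assumed, so the inequality can be used before anything is known about the solution. Combining it with moment estimates, we obtain the central a priori bound.

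\begin{theorem}\label{T2}
Every solution on $[0,\infty)$ has finite total entropy production: $\int_0^\infty\rho D\,dx<\infty$.
\end{theorem}

To prove this we show that infinite production would force the density to become infinite at a finite value of $x$.

Our main result is the following classification. Let $\kappa_1\sqrt T$ be the Chapman--Enskog heat conductivity. Thus $\kappa_1=-\frac14\int A\,\mathcal L^{-1}(AM)$, where $M$ is the standard Gaussian, $\mathcal L$ is the linearization of $Q$ at $M$, and $A=\xi(|v|^2-5)$.

\begin{theorem}\label{T3}
For every solution on $[0,\infty)$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] There are a Maxwellian $M_\infty$ with the same fluxes and a constant $c>0$ such that, for all $k$,
\[
\int\jv^k|F(x,v)-M_\infty(v)|\,dv\le
\begin{cases}C_ke^{-cx}&\text{if $M_\infty$ is not sonic},\\ C_k(1+x)^{-1}&\text{if $M_\infty$ is sonic}.\end{cases}
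\]
\item[(b)] The fluxes satisfy $j=0$, $\tau=0$, $E<0$. As $x\to\infty$,
\[
\rho T\to P,\qquad T(x)\sim\Big(\frac{3|E|\,x}{4\kappa_1}\Big)^{2/3},
\]
and $\rho^{-1}T^{3/2}F(x,u+\sqrt T\,v)$ tends to the standard Gaussian in $L^1(\jv^kdv)$ for all $k$.
\end{enumerate}
Case {\rm(b)} is impossible if $F(0,v)\le Ce^{-|v|^\alpha}$ with $\alpha>1$. In particular it is impossible if $F(0,\cdot)$ has a Gaussian bound.
\end{theorem}

The exponential rate includes the characteristic case $u_1=0$. Applying the theorem at both ends of the line gives a Liouville theorem.

\begin{theorem}\label{T4}
A solution on $\R$ is either a constant Maxwellian or a Lax shock profile. In the second case $j\neq0$, and $F$ tends to a supersonic Maxwellian upstream and to its subsonic Rankine--Hugoniot partner downstream. Both limits are attained exponentially fast in $L^1(\jv^kdv)$ for every $k$.
\end{theorem}

\subsection{Applications to shock and boundary layers}
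By Theorem \ref{T4}, shocks are the only nonconstant planar traveling waves of a hard-sphere gas. There are no unbounded waves and no waves that connect to vacuum or to zero temperature. In the structure problem for large shocks, the boundary conditions and the exponential decay needed in stability theory are automatic: any nonconstant solution on the line has them.

By Theorem \ref{T3} and \eqref{RH}, the fluxes of any half-space flow satisfy one of the conditions
\[
j\ne0,\quad 0<jE-|\tau|^2\le\tfrac{25}{16}P^2,\qquad\text{or}\qquad j=0,\quad\tau=0,\quad E\le0 .
\]
This holds whatever the boundary condition at $x=0$. In particular, the Kramers problem ($j=0$, $\tau\ne0$) has no solution for the nonlinear equation, however small $\tau$ is, although its linearization is solvable \cite{BCN}.

\subsection{Discussion and open problems}

\subsubsection{Relation to previous work}
The closest results are those of \cite{PZ1} and of Nazarov and Zumbrun \cite{NZ}, who replaced $H^1$ convergence by uniform smallness of the deviation from equilibrium. Invariant manifolds near a Maxwellian are also constructed in \cite{LY,PZ2}, weak shocks in \cite{CN,MZ}, and linear or small boundary layers in \cite{BCN,CGS,GPS,UYY}. All these works either start from convergence or stay near a given Maxwellian. Their conclusions hold in Gaussian-weighted norms, while ours hold in polynomially weighted ones.

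For large data, Arkeryd and Nouri \cite{AN} studied the Milne problem for a truncated collision kernel. Entropy restrictions on layers that are assumed to converge appear in \cite{BGH,BGS}. We know of no earlier classification of solutions of \eqref{B} without a condition at infinity.

Several tools are borrowed. The mass coordinate of Section \ref{s3} is classical, and so is Povzner's inequality \cite{P}, with the constant $4/(k+2)$ of \cite{Bo}. Theorem \ref{T1}(ii) combines Lions' compactness theorem \cite{L,BD} with the square-root linearization used in hydrodynamic limits \cite{GSR}. Our derivation of Fourier's law follows the weak compactness scheme of \cite{BGL}. The relation between $L^4$ Strichartz norms and the collision manifold appears in \cite{Fo}. The use of the entropy flux to obtain a rate is a nonlinear form of an observation of Nazarov reported in \cite{PZ1}.

The entropy production bounds of \cite{CC,V1} depend on a priori bounds for $F$. Theorem \ref{T1} is consistent with the counterexamples of \cite{BC}, since it does not estimate the relative entropy and $M$ need not have the energy of $F$.

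\subsubsection{Open problems}
We classify solutions but do not construct them. In particular, we do not prove that case (b) occurs, although the Chapman--Enskog expansion predicts it. Nor do we address uniqueness or stability of large shocks. It would also be interesting to weaken (H2) to polynomial decay, where fast particles could support other far fields.

\medskip
{\bf A glossary of notation:} We write $\jv=(1+|v|^2)^{1/2}$, $t_\pm=\max(\pm t,0)$, and
\[
|f|_k=\int\jv^k|f|,\qquad \|g\|_k^2=\int\jv^kg^2,\qquad \pair{\cK}=\frac1\rho\iint\cK(v,v_*)FF_* .
\]
The main scalar quantities are
\[
n=\int|\xi|F,\qquad R_k=\pair{r^k},\qquad e=\frac1\rho\int|v|^2F,\qquad H=\int\xi F\log F,\qquad G=-H .
\]
Thus $N=R_1$, and $R_k\asymp\int|v-u|^kF$ for $k\ge1$. We put $a=\nu_F/\rho$, $w=N/\rho$ and $\Lambda=\rho/w^3$, so that
\[
\max(|v-u|,w/2)\le a(v)\le|v-u|+w .
\]
Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are universal in Section \ref{s2}. Afterwards they may depend on the solution and on fixed exponents, but never on position.

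\section{Entropy production at a fixed position}\label{s2}

In this section $F$ depends only on $v$. We use four known facts.
\begin{enumerate}
\item[(F1)] The operator $\phi\mapsto\int e^{i(z\cdot v+t|v|^2)}\phi(v)\,dv$ is bounded from $L^2(\R^3)$ to $L^{10/3}(\R^4)$ \cite{S}.
\item[(F2)] $\|\nabla Q^+(f,f)\|_{L^2}\lesssim\|\jv^2f\|_{L^2}^2$ \cite{BD}.
\item[(F3)] A nonzero integrable $F\ge0$ with $FF_*=F'F'_*$ almost everywhere is a Maxwellian; see \cite{V2}.
\item[(F4)] If $\gamma$ is orthogonal to $1,v,|v|^2$ in $L^2(M\,dv)$, then
\[
\iiint rMM_*(\gamma'+\gamma'_*-\gamma-\gamma_*)^2\ge c\int\jv M\gamma^2,
\]
uniformly for $M$ in a compact set of Maxwellians \cite{Gr}.
\end{enumerate}

\noindent{\bf Proof of Theorem \ref{T1}.}
We may assume $D<\infty$. By the normalization, $a\asymp\jv$ and $d\pi=rFF_*\,d\sigma\,dv_*dv$ is a probability measure.

(i) Interpolating (F1) with the trivial $L^1\to L^\infty$ bound gives a bound from $L^{12/7}$ to $L^4$. For $\phi\ge0$, the fourth power of the $L^4$ norm is the integral of $\phi\phi_*\phi'\phi'_*$ against the delta functions of momentum and energy. That measure is a constant multiple of $r\,d\sigma\,dv_*dv$. Taking $\phi=F^{7/12}$, we obtain
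\[
\int(F'F'_*)^{7/12}(FF_*)^{-5/12}\,d\pi\le C .
\]
We have $\int\log(FF_*/F'F'_*)\,d\pi=2D$ and $\int\log(FF_*)\,d\pi=2\int aF\log F$. Jensen's inequality therefore gives
\begin{equation}\label{up}
\int aF\log F\le C+\tfrac72D .
\end{equation}

Next use $p\log t\le(p-q)\log(p/q)+qt$, with $p=FF_*$, $q=F'F'_*$ and $t=\min(\langle v'\rangle,\langle v'_*\rangle)$. The pre-postcollisional change of variables gives $\iiint rqt\le2|F|_1^2\le C$. Each of $\xi'$ and $\xi'_*$ is uniformly distributed on an interval of length $r$, so $t\ge r/8$ with $\sigma$-probability at least $\frac12$. Hence $\iint r\log^+(r/8)FF_*\lesssim1+D$.

Half of the mass lies in $|v_*|\le2$, so this implies $\int\jv F\log\jv\lesssim1+D$. Together with \eqref{up} and $F\log^-F\le5F\log\jv+\jv^{-5}$, this proves (i).

(ii) Consider first a sequence $F_i$ with $D(F_i)\to0$. By (i), $\jv F_i$ is tight and uniformly integrable. So $F_i$ is the sum of a uniformly bounded function supported in a fixed ball and a remainder with arbitrarily small $|\cdot|_1$ norm. By (F2), $Q^+(F_i,F_i)$ is precompact in $L^1$.

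The Cauchy--Schwarz inequality gives $|Q(F_i,F_i)|_0\lesssim D(F_i)^{1/2}$. The functions $a_i\ge\frac12$ are uniformly Lipschitz. It follows that $F_i$ is precompact for $|\cdot|_1$. By Fatou's lemma and (F3), it converges to the unique normalized Maxwellian $M_0$.

Thus $\|\sqrt F-\sqrt{M_0}\|_1$ is as small as we wish when $\eps_0$ is small. Choose $M$ near $M_0$ to minimize $\|g\|_0$, where $g=\sqrt F-\sqrt M$. Then $\|g\|_1$ is small, and (F4) applies to $\gamma=g/\sqrt M$. We have
\[
\sqrt{F'F'_*}-\sqrt{FF_*}=\sqrt{MM_*}\,(\gamma'+\gamma'_*-\gamma-\gamma_*)+g'g'_*-gg_* .
\]
Taking norms in $L^2(r\,d\sigma\,dv_*dv)$ gives $\sqrt D\ge c\|g\|_1-C\|g\|_1^2$. Hence $\|g\|_1^2\lesssim D$.

It remains to treat the large values of $F$. The set $\Omega=\{|v_*|\le1,\ F_*\ge c\}$ has measure at least $c$, and $\{F>L^{1/4}\}$ has measure at most $L^{-1/4}$. For fixed $v$ and $\sigma$, the map $v_*\mapsto v'$ is injective off a half-line, with Jacobian $\frac18(1+\sigma\cdot(v_*-v)/r)$. The same holds for $v'_*$, with $-\sigma$ in place of $\sigma$.

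So if $L$ is large, then for every $v$ there is a subset of $\Omega\times S^2$, of measure bounded below, on which $r\gtrsim\jv$ and $F',F'_*\le L^{1/4}$. If $F(v)>L$, the integrand of $D$ on this subset is at least $c\jv F\log F$. \qed

\medskip
We record some consequences. Let $h(F|M)=F\log(F/M)-F+M$. Then $h\lesssim g^2(1+\log^+(F/M))$, where $g=\sqrt F-\sqrt M$. So in case (ii), for any $M$ in a compact set of Maxwellians,
\begin{equation}\label{hb}
\int\jv\,h(F|M)\lesssim D+\|\sqrt F-\sqrt M\|_3^2 .
\end{equation}
For general $F$, Theorem \ref{T1} applies to $\Lambda^{-1}F(u+wv)$, whose entropy production is $D/N$. If $D\le\eps_0N$, part (ii) implies $n\gtrsim N$. Therefore, for all $F$,
\begin{equation}\label{Nn}
n\le N+|j|,\qquad N\lesssim n+D,\qquad \rho^{-1}|Q(F,F)|_0\lesssim\sqrt{ND}\lesssim\sqrt{nD}+D .
\end{equation}
Part (i) gives
\begin{equation}\label{ent}
\int aF\Big(\Big|\log\frac F\Lambda\Big|+\log\Big\langle\frac{v-u}w\Big\rangle\Big)\lesssim N+D,\qquad
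|G+j\log\Lambda|\lesssim\Big(1+\frac{|j|}N\Big)(N+D).
\end{equation}

\section{Moment estimates}\label{s3}

From now on $F$ is a solution on $[0,\infty)$. Equation \eqref{B} is invariant under $F\mapsto\lambda V^3F(\lambda x,Vv+b)$ for $b\perp e_1$. We may therefore assume
\[
P=1,\qquad j\in\{-1,0,1\},\qquad\tau=0\ \text{ if }j\ne0 .
\]
Then $\rho\ge n^2\ge j^2$.

We use the mass coordinate $y=\int_0^x\rho$, in which $\xi\partial_yF=Q(F,F)/\rho$. A prime on a function of $y$ denotes $d/dy$. The transformation
\[
F^{V,b}(y,v)=V^5F(y,Vv+b)
\]
preserves this equation and the condition $P=1$. It multiplies $j$, $n$ and $D$ by $V$, and $R_k$ by $V^{2-k}$. For $\psi$ of polynomial growth,
\begin{equation}\label{weak}
\Big(\int\xi\psi F\Big)'=\tfrac12\pair{\cK_\psi},\qquad \cK_\psi=r[\psi],\qquad[\psi]=\int(\psi'+\psi'_*-\psi-\psi_*)\,d\sigma .
\end{equation}
Multiplying the equation by $\log(F+\eps)$ and letting $\eps\downarrow0$ gives the $H$-theorem $G'=D$. The loss term converges by dominated convergence and the gain term by monotone convergence.

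By \eqref{Nn}, for any interval $J$,
\[
\int_J|\xi\partial_yF|_0\lesssim\Big(\max_Jn\cdot|J|\int_JD\Big)^{1/2}+\int_JD .
\]
Suppose that $|J|\ge1$, that $n_0$ is a value of $n$ on $J$, and that $\eta\le1$. Then
\begin{equation}\label{var}
|J|\int_JD\le\eta n_0\quad\Longrightarrow\quad\int_J|\xi\partial_yF|_0\lesssim\sqrt\eta\,n_0 .
\end{equation}
In the same way,
\begin{equation}\label{ngrow}
n(y)\lesssim(1+y)\big(1+G(y)-G(0)\big).
\end{equation}

\begin{lemma}\label{L1}
$\int_JR_2\,dy\le16(1+|J|)$ for every interval $J$.
\end{lemma}

\begin{proof}
Put $s=|\xi|+|\xi_*|$. Since $|\xi'|+|\xi'_*|\ge r|\sigma_1|$, we have $\cK_{|\xi|}\ge r^2/2-rs\ge r^2/4-s^2$. Thus $(\int\xi|\xi|F)'\ge R_2/8-2$, while $|\int\xi|\xi|F|\le1$.
\end{proof}

Let $\mu_k^\pm=\int\xi_\pm^kF$ and $\mu_k=\mu_k^++\mu_k^-$. The next lemma rests on the fact that particles moving toward $x=0$ are controlled by the solution there.

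\begin{lemma}\label{L2}
The variable $y$ ranges over all of $[0,\infty)$. For each $k\ge2$, the quantities
\[
\mu_k,\qquad\int_0^yR_k,\qquad\frac1n,\qquad\frac e{1+R_2}
\]
are bounded by polynomials in $y$. If $F(0,v)\le Ce^{-|v|^\alpha}$, then $\mu_3^-\lesssim(1+y)^{1/\alpha}$.
\end{lemma}

\begin{proof}
The variables $\xi'$ and $\xi'_*$ are uniform on $[-B,A]$, where $A=\frac12(r+\xi+\xi_*)\ge\max(\xi,\xi_*)$ and $B=r-A$. Also $r\le2B_++s$.

Take $\psi=\xi_-^k$ with $k\ge2$. Separating the cases $B\ge4s$ and $B<4s$, we find
\[
\cK_\psi\ge\frac{2(B_+^{k+1}-A_-^{k+1})}{k+1}-(2B_++s)(\psi+\psi_*)\ge\frac{B_+^{k+1}}{k+1}-10s(\psi+\psi_*).
\]
We have $n=2\mu_1^-+j$, $\mu_1^-\mu_k^-\le\rho\mu_{k+1}^-$, $|j|\le\rho$ and $\mu_k^-\le1+\mu^-_{k+1}$. Hence \eqref{weak} yields
\begin{equation}\label{back}
(\mu_{k+1}^-)'+\frac{\pair{B_+^{k+1}}}{2k+2}\le40(1+\mu_{k+1}^-).
\end{equation}
The constant does not depend on $k$, so $\mu_k^-(y)\le C(Ck)^{k/\alpha}e^{40y}$. H\"older's inequality gives $\mu_m^-\le(\mu_k^-)^{(m-2)/(k-2)}$ for $2\le m<k$. Choosing $k=m+1+\lceil y\rceil$, we get $\mu_m^-\lesssim(1+y)^{(m-2)/\alpha}$. By \eqref{back}, $\int_0^y\pair{B_+^{k+1}}$ also grows at most polynomially.

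Now take $\psi=\xi_+^k$ with $k\ge7$. From $A\le B_++\xi_++\xi_{*+}$ we get
\[
A_+^{k+1}\le2(\xi_+^{k+1}+\xi_{*+}^{k+1})+C_k(B_+^{k+1}+|\xi_*|\psi+|\xi|\psi_*).
\]
Since $r\ge\xi-|\xi_*|$, it follows that
\[
(\mu_{k+1}^+)'\le-\tfrac12\mu_{k+1}^++C\pair{B_+^{k+1}}+C\frac n\rho\mu_k^+
\le C\pair{B_+^{k+1}}+C\rho\Big(\frac n\rho\Big)^{k+1}.
\]
The last term is $O(1+\mu_{k+1}^-)$ by Jensen's inequality. This bounds $\mu_k$, and hence $\int_0^yR_k$, for large $k$. Interpolation with $k=2$ gives the other values.

Next, $n\ge1/\mu_3$ and $\rho\ge n^2$. In particular $y\to\infty$ as $x\to\infty$. Finally, $\bar b=\int\xi^2v_\perp F$ satisfies $|\bar b'|\lesssim R_3$ and $|u_\perp-\bar b|^2\le\mu_4R_2$. Since $|u_1|\le1$ and $e=|u|^2+R_2/2\rho$, the bound on $e$ follows.
\end{proof}

Because the solution exists for all $x\ge0$, we have
\begin{equation}\label{len}
\int_0^\infty\frac{dy}\rho=\infty .
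\end{equation}

\begin{corollary}\label{C1}
There is $K_0\ge1$ such that $\liminf_{y\to\infty}y^{-K_0}G(y)\le0$.
\end{corollary}

\begin{proof}
For $\xi<0$, the inequality $\xi\partial_yF\ge-aF$ gives
\[
|\xi|\log^+F(y,v)\le C|\xi|+\int_0^y(|v|+\sqrt e)\,dy .
\]
Also $F\log^-F\le|v|F+Ce^{-|v|/2}$. By Lemmas \ref{L1} and \ref{L2},
\[
G\le\int\xi_-F\log^+F+\int\xi_+F\log^-F\le C(1+y)^C\rho\,(1+R_2).
\]
If $G\gtrsim y^{C+2}$ for all large $y$, then Lemma \ref{L1} contradicts \eqref{len}.
\end{proof}

We next turn polynomial bounds into uniform ones. The usual Povzner inequality gives no information on collisions between two fast particles with small $\xi$, and $P$ does not control such particles. We therefore give them extra weight.

\begin{lemma}\label{L3}
For $k\ge4$ there is $\psi\in C^2(\R^3)$, homogeneous of degree $k$, such that
\[
\cK_\psi\le-c\,r^3(|v|+|v_*|)^{k-2}+C\big(\xi^2|v_*|^{k-1}+\xi_*^2|v|^{k-1}\big).
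\]
\end{lemma}

\begin{proof}
Let $\phi_0=|v|^k$, $\phi_\delta=|v|^k\exp(-\xi^2/\delta^2|v|^2)$ and $\psi=\eta\phi_0+\phi_\delta$. By homogeneity assume $|v|^2+|v_*|^2=1$. Then $|[\phi_0]|\le Cr^2$.

Suppose first that $\xi=\xi_*=0$. Then $|\xi'|=|\xi'_*|=r|\sigma_1|/2$, and $2^{-1/2}\le\max(|v'|,|v'_*|)\le1$. This gives the two bounds
\[
[\phi_\delta]\le[\phi_0]-c\min(1,r^2/\delta^2),\qquad[\phi_\delta]\le C\delta/r-|v|^k-|v_*|^k .
\]
Use the first for $r$ below a small fixed number, and the second otherwise. For all small $\delta$ we get $[\phi_\delta]\le-c_1r^2$, with $c_1$ independent of $\delta$. Fix $\eta>0$ so that $[\psi]\le-c_1r^2/2$ for these pairs.

If $v_*=0$, then $|v'|^2$ is uniform on $[0,1]$, and $[\psi]\le\eta(\frac4{k+2}-1)+C\delta$. Fix $\delta$ so that this is negative. The lemma then holds when $\min(|v|,|v_*|)$ is small.

For the remaining pairs it suffices to show $[\psi]\le-cr^2+C(\xi^2+\xi_*^2)$. The function $\psi$ is $C^2$ and even in $\xi$. Its spherical means are $C^2$ and even in the first coordinate of the center, and Lipschitz in the square of the radius. So replacing $\xi$ and $\xi_*$ by $0$ changes both $[\psi]$ and $r^2$ by $O(\xi^2+\xi_*^2)$. The claim now follows from the first case when $\xi^2+\xi_*^2\le\frac12$, and it is trivial otherwise.
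\end{proof}

\begin{proposition}\label{P1}
Let $k,\ell\ge4$ and $J=[y_0-\ell,y_0+\ell]$. Consider a solution on $J$ with $P=1$, $|j|\le C_0$, and $\int_Ie\le C_0$ for each unit interval $I\subset J$. Then
\[
\sup_{|y-y_0|\le1}\int\xi^2|v|^{k-1}F+\int_{y_0-1}^{y_0+1}\Big(R_{k+1}+\frac{|F|_{k-1}}\rho\Big)\le C+Ce^{-c\ell}\int_JR_{k+1},
\]
where $c$ and $C$ depend only on $k$ and $C_0$.
\end{proposition}

\begin{proof}
Put $Z=\int\xi\psi F$, $X=\int\xi^2|v|^{k-1}F$ and $\cA=\pair{r^3(|v|+|v_*|)^{k-2}}\ge R_{k+1}$. Lemma \ref{L3}, and Taylor's formula for $\xi|v|^{k-1}$, give
\begin{equation}\label{ZX}
Z'\le-c\cA+C|F|_{k-1}/\rho,\qquad|X'|\lesssim\cA .
\end{equation}
By Lemma \ref{L1}, $e+R_2\le C$ on at least half of each unit interval. At these points $|u|\le C$. Expanding about $u$, and writing $Z=j\psi(u)+\int\xi(\psi-\psi(u))F$, we get $X+|Z|\lesssim1+R_{k+1}$ there. So each unit interval $I$ contains a point where
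\begin{equation}\label{pt}
X+|Z|\lesssim1+\int_IR_{k+1}.
\end{equation}

Let $1\le|I|\le2$. By \eqref{ZX} and \eqref{pt}, $2\sup_IX\le s^{k-1}$, where $s$ is defined by $s^{k-1}=C(1+\int_I\cA)$. Thus $\int_{|v|\le s}\xi^2F\ge\frac12$ on $I$, and so $\int_{|v|\le s}F\ge1/2s^2$. Counting only collisions with these particles, we find
\[
\frac1\rho\int_{|v|\ge2s}|v|^{k+1}F\lesssim s^2\cA .
\]
For $L\ge2$ it follows that $|F|_{k-1}/\rho\lesssim1+(Ls)^{k-3}e+L^{-2}\cA$. By Young's inequality,
\begin{equation}\label{abs}
\int_I|F|_{k-1}/\rho\le\eps\int_I\cA+C_\eps\qquad\text{for every }\eps>0 .
\end{equation}

Let $S_i=\int_{|y-y_0|\le i}\cA$. Integrate \eqref{ZX} between two points satisfying \eqref{pt}, one in each component of $\{i\le|y-y_0|\le i+1\}$. Absorb the error term by \eqref{abs}. For $1\le i\le\ell-1$ this gives
\[
S_i\lesssim i+\int_{i\le|y-y_0|\le i+1}R_{k+1}\le i+S_{i+1}-S_i .
\]
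Hence $S_i\le\vartheta S_{i+1}+i$ with $\vartheta<1$. Iterate this, and use the first inequality at the last index. We obtain $S_1\lesssim1+e^{-c\ell}\int_JR_{k+1}$. The other two terms were bounded above by $C(1+S_1)$.
\end{proof}

If $j=\pm1$, then $\rho\ge1$, and $\tau=0$ gives $|u_\perp|^2=|\int\xi(v_\perp-u_\perp)F|^2\le R_2$. Thus $e\lesssim1+R_2$. Proposition \ref{P1} with $\ell=y_0$, together with Lemma \ref{L2}, shows that for all $k\ge2$
\begin{equation}\label{unif}
\sup_y\int\xi^2\jv^kF+\sup_y\int_y^{y+1}\Big(R_k+\frac{|F|_k}\rho\Big)<\infty\qquad(j\ne0).
\end{equation}

\section{Cold beams and hydrodynamic windows}\label{s4}

The second bound in \eqref{ent} degenerates when $N\ll|j|$, that is, when the gas is close to a beam of zero temperature. We first exclude this.

\begin{lemma}\label{L4}
If $j\ne0$, there is $c_0>0$ such that $\{N\ge c_0\}$ has measure at least $c_0$ in every unit interval.
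\end{lemma}

\begin{proof}
If $j=-1$, reflect $y$ and $\xi$. Then in both cases $j=1$, and upstream means decreasing $y$. Put $z=v-e_1$.

If the lemma fails, \eqref{unif} provides points tending to infinity at which $N\to0$ and $R_4\lesssim1$. There $R_2,R_3\to0$. Since $1=P=1/\rho+O(R_2)$, we get $\rho\to1$, $u\to e_1$ and $\int|z|^3F\to0$. The flux $\int\xi|z|^2F$ is constant, so
\begin{equation}\label{Th}
\int\xi|z|^2F=0\qquad\text{for all }y .
\end{equation}

Call $v$ \emph{cold} if $|z|\le\frac14$, and \emph{hot} otherwise. Let $\psi=|z|^2(1-4|z|^2)_+^3$. Let $0\le\phi\le1$ be smooth, equal to $1$ for $|z|\le\frac18$ and to $0$ for hot $v$. Define
\[
\Phi=\int\xi\psi F,\qquad m=\int\xi\phi F,\qquad\beta_k=\frac1\rho\int_{\rm hot}\jv^kF .
\]
At the points found above, $\Phi\to0$ and $m\to1$. Suppose that $\Phi_0=\Phi(y_0)$ is small and $m(y_0)\ge\frac12$. We work on $I=[y_0-1,y_0]$ and write $\Phi_1=\Phi(y_0-1)$.

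\emph{Step 1: the beam persists.} Let $\gamma=r\int(\psi'+\psi'_*)\,d\sigma$. Then $\Phi'\ge\frac12\pair\gamma-C(1+\sqrt e)\Phi$. By Gronwall's inequality,
\[
\Phi_1\lesssim\Phi\lesssim\Phi_0\ \text{ on }I,\qquad\int_I\pair\gamma\lesssim\Phi_0 .
\]
Consider the collision sphere, whose diameter is $[v,v_*]$. If it meets the cold ball and $r\ge\frac1{100}$, then $\gamma\gtrsim1/r$ and $\cK_\phi\lesssim1/r$. If $r<\frac1{100}$, then either $\cK_\phi=0$, or the sphere meets $\{\frac18\le|z|\le\frac14\}$ and $\psi\gtrsim1$ on it. So $\cK_\phi\lesssim\gamma$ in all cases. Hence $m\ge m(y_0)-C\Phi_0$ on $I$.

It follows that the cold mass is comparable to $1$ on $I$, and that most of it lies in $|z|\le\frac18$. Thus $\pair\gamma\gtrsim\beta_{-1}$. By \eqref{unif} and the Cauchy--Schwarz inequality,
\[
\int_I\beta_{-1}\lesssim\Phi_0,\qquad\int_I\beta_1\lesssim\Phi_0^{1/2}.
\]

\emph{Step 2: the beam is colder upstream.} For $v_*=e_1$ we have $|z'|^2+|z'_*|^2=|z|^2$. Since $\psi/|z|^2$ decreases with $|z|$, it follows that $\cK_\psi(v,e_1)>0$ for $z\ne0$. For $|z_*|\le|z|\le2$, we also have $\cK_\psi(v,v_*)\ge\cK_\psi(v,e_1)-C|z|^2|z_*|$. Pairs of cold velocities therefore contribute at least $-C\Phi^{3/2}$ to $\Phi'$.

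If $v$ is hot and $v_*$ is cold, then $\cK_\psi\ge(c-C|z_*|)/\jv-C\jv|z_*|^2$. For two hot velocities we keep only the loss term. Altogether,
\[
\Phi'\ge c\beta_{-1}-C\Phi(\Phi^{1/2}+\beta_1),\qquad\text{so}\qquad\Phi_1+c\int_I\beta_{-1}\le\Phi_0+C\Phi_0^{3/2}.
\]
Choose a point of $I$ where $\beta_{-1}\lesssim\int_I\beta_{-1}$ and $\beta_{19}\lesssim1$. There $\beta_0$ is small, so $\rho\lesssim1$. By \eqref{Th} and H\"older's inequality,
\[
\Phi\le\int\xi_+|z|^2F=\int\xi_-|z|^2F\lesssim\beta_3\lesssim\beta_{-1}^{4/5}
\]
at that point. Thus $\int_I\beta_{-1}\gtrsim\Phi_1^{5/4}$. For small $\Phi_0$ we conclude that $\Phi_1\le\Phi_0-c\Phi_0^{5/4}$.

\emph{Step 3: conclusion.} Start where $m\ge\frac34$ and $\Phi_0$ is small, and iterate. We get $\Phi(y_0-i)\lesssim(\Phi_0^{-1/4}+i)^{-4}$. The sum of these numbers is small, so $m\ge\frac12$ persists.

If the original $j$ was $1$, the iteration reaches $[0,1]$. This gives points there with $m\ge\frac12$ and $\Phi$ arbitrarily small, which contradicts (H2).

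If it was $-1$, the iteration never ends. We have $a\lesssim|z|+\Phi^{1/2}+\beta_1$. So $\int_{y_0-i}^{y_0}a\lesssim1$ for $|z|\le1/i$. For these velocities and large $i$, the inequality $\xi\partial_yF\ge-aF$ gives $F(y_0-i,v)\lesssim F(y_0,v)\lesssim1$. Hence $m(y_0-i)\lesssim i^{-3}+i^2\Phi(y_0-i)\to0$, again a contradiction.
\end{proof}

Call a point \emph{warm} if $j=0$, or if $N\ge c_0$ there.

\begin{lemma}\label{L5}
At warm points $|G|\lesssim n+D$. If $j\ne0$, then also $\log\rho\lesssim n+D$.
\end{lemma}

\begin{proof}
For $j=0$ this follows from \eqref{Nn} and \eqref{ent}. Let $j\ne0$, so that $n\ge1$. The set $\{|\xi|\ge1/2n\}$ carries at least half of $\int\xi^2F$. Since $\mu_3\lesssim1$, the integral of $|\xi|F$ over this set is bounded below.

If $\rho\ge4n$, then $|v-u|\ge|\xi|/2\ge1/4n$ on this set, and \eqref{ent} gives $\log(\rho/4nN)\lesssim N+D$. This proves the bound on $\rho$. Since $\Lambda=\rho^4/N^3$, the bound on $G$ follows from \eqref{ent}.
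\end{proof}

We now describe the solution on long intervals with little entropy production. Fix $K\ge1$ and a small $\eta_0>0$. Let $Y$ be a large parameter; limits and $o(1)$ refer to a sequence $Y\to\infty$.

A \emph{window} is an interval $J\subset[0,Y^K]$, with $|J|\ge Y^{1/5}$, on which $n$ takes a value $n_0\in[Y^{-K},Y^K]$ such that
\[
|J|\int_JD\le\eta_0n_0,\qquad|j|\le\eta_0n_0 .
\]
By \eqref{var}, $n_0/2\le n\le2n_0$ on $J$. Let $J^\circ$ be the set of points of $J$ at distance at least $Y^{1/6}$ from its ends.

\begin{lemma}\label{L6}
At the points of a window where $D\le\eta_0n_0$, we have $N\asymp n$ and $\rho\asymp n^2$. The values of $u_\perp$ at these points differ by $O(1/n_0)$. If $b$ is one of these values and $k\ge2$, then on each unit interval $I\subset J^\circ$,
\[
n_0^{k-2}\int_IR_k+n_0^k\sup_I\int\xi^2|v-b|^kF\lesssim1 .
\]
\end{lemma}

\begin{proof}
Take such a point, and let $\rho_1,w_1,b$ be the values of $\rho,w,u_\perp$ there. By \eqref{Nn}, $N\asymp n$ at this point, and Theorem \ref{T1}(ii) applies. It gives $\rho_1w_1^2\lesssim P=1$ and $\int_{|v-b|\le w_1}|\xi|F\gtrsim n_0$.

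By \eqref{var}, the last bound holds on all of $J$ if $\eta_0$ is small. So $F$ has mass at least $c\rho_1$ in this ball throughout $J$. Consequently
\[
\frac1\rho\int|v-b|^2F\lesssim w_1^2+\frac{R_2}{\rho_1}\lesssim\frac{1+R_2}{\rho_1}\qquad\text{on }J .
\]
Let $V=\max(\rho_1^{-1/2},1/Yn_0)\lesssim1/n_0$. Proposition \ref{P1} applies to $F^{V,b}$, with $y_0\in J^\circ$ and $\ell=Y^{1/6}$. Its right side is bounded, by Lemma \ref{L2}.

In particular $\mu_3\lesssim V$. Since $n\mu_3\ge1$, we get $V\asymp1/n_0$. For large $Y$ this forces $\rho_1\asymp n_0^2$, and the moment bounds follow.

At a second such point, the ball $|v-b|\le w_1$ carries a fixed fraction of the mass, and the mean of $|v-u|$ is at most $w\lesssim1/n_0$. So $|u-b|\lesssim1/n_0$ there.
\end{proof}

Fix $k_*$ large in terms of $K$. Call a point of $J^\circ$ \emph{regular} if $n_0^{k_*-2}R_{k_*}\le C$. Here $C$ is chosen so that regular points fill at least half of each unit interval in $J^\circ$. A \emph{fluid point} is a regular point, depending on $Y$, at which $D/n\to0$ and $j/n\to0$.

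\begin{lemma}\label{L7}
At a fluid point,
\begin{equation}\label{fl}
G=\theta-5j\log n+O\big(|j|+Y^{1/100}D+Y^{-10K}\big),\qquad|\theta|\lesssim\sqrt{nD},
\end{equation}
where $\theta$ has the following form.
\begin{enumerate}
\item[(i)] If $j=0$, then $\tau=0$ and $\theta=(\frac\pi4+o(1))n^2E$.
\item[(ii)] If $j\ne0$, then $\theta=(\frac\pi4+o(1))\,jn^2|u_\perp|^2$, and $nD\gtrsim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=\sqrt{D/n}$, $\iota=j/N$, $b=u_\perp$ and $E_b=E-2b\cdot\tau+j|b|^2$. The function $\hat F=\Lambda^{-1}F(b+wv)$ has mass $1$, mean $\iota e_1$ and bounded moment of order $k_*$. Its momentum and energy fluxes are
\[
\hat P=\frac1{\rho w^2},\qquad\hat\tau=\frac{\tau-jb}{\rho w^2},\qquad\hat E=\frac{E_b}{\rho w^3}.
\]
Theorem \ref{T1} gives a Maxwellian $\hat M$, with parameters $\hat\rho,\hat u,\hat T$, such that $g=\hat F^{1/2}-\hat M^{1/2}$ satisfies $\|g\|_1\lesssim d$. Thus $|\hat F-\hat M|_3\lesssim d$. Comparing moments gives $\hat\rho=1+O(d)$, $\hat u=\iota e_1+O(d)$, and
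\[
\hat\tau=O(d),\quad\hat P=\hat T+O(d+\iota^2),\quad\hat E=5\hat T\iota+O(d+|\iota|^3),\quad\frac nN=\Big(\frac{2\hat T}\pi\Big)^{1/2}+o(1).
\]
Define $\theta=N\hat E/2\hat T$. Then
\begin{equation}\label{theta}
\tau-jb=O(d),\qquad\theta=(\tfrac\pi4+o(1))n^2E_b=(\tfrac52+o(1))j+O(nd).
\end{equation}
Since $\log\hat M$ is a collision invariant,
\[
\int\xi\hat F\log\hat F=\int\xi h(\hat F|\hat M)-\frac{\hat E}{2\hat T}+\hat u_1\Big(\frac{\hat P}{\hat T}-\hat\rho\Big)+\frac{\hat u_\perp\cdot\hat\tau}{\hat T}+O(|\iota|).
\]
The last three terms are $O(d^2+|\iota|)$. By \eqref{hb}, the first is $O(d^2+\|g\|_3^2)$. Splitting at $|v|=Y^{1/200}$ gives $\|g\|_3^2\lesssim Y^{1/100}d^2+Y^{-11K}$. Finally, $H=N\int\xi\hat F\log\hat F+j\log\Lambda$ and $\Lambda\asymp n^5$. This proves the expansion of $G$.

If $j=0$, the other assertions follow at once from \eqref{theta}. If $j\ne0$, then $n\to\infty$, and \eqref{theta} gives $b=O(d)$ and $E_b\to0$. So the constant $E$ vanishes, and $E_b=j|b|^2$. Now $|\theta|\lesssim n^2d^2$, which is compatible with \eqref{theta} only if $nd\gtrsim1$. Then \eqref{theta} also gives $|\theta|\lesssim nd$.
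\end{proof}

The last lemma of this section produces fluid points.

\begin{lemma}\label{L8}
Let $I\subset[0,4Y]$ be an interval with $|I|\ge Y^{3/4}$, and let $Y^{-K}\le\Gamma\le Y^K$. Suppose that $n\le Y^K$ and $n+|G|\gtrsim\Gamma$ on $I$, and that $\int_ID\lesssim Y^{1/8}\Gamma$. If $j\ne0$, suppose also that $\Gamma\to\infty$. Then $I$ contains a fluid point at which
\[
n\gtrsim\Gamma,\qquad D\lesssim\frac1{|I|}\int_ID,\qquad G=\theta-5j\log n+O(|j|+\Gamma Y^{-1/2}).
\]
\end{lemma}

\begin{proof}
The mean $\bar D$ of $D$ over $I$ is $O(\Gamma Y^{-5/8})$. Choose a subinterval $J$, of length comparable to $Y^{1/4}$, on which the mean is at most $\bar D$. By Lemma \ref{L4}, $J$ contains a warm point with $D\lesssim\bar D$. By Lemma \ref{L5}, $n\gtrsim\Gamma$ there.

Since $|J|\int_JD\lesssim\Gamma Y^{-1/8}$, the interval $J$ is a window, with $K+1$ in place of $K$. Choose a regular point of $J$ with $D\lesssim\bar D$, and apply Lemma \ref{L7}.
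\end{proof}

\section{Finiteness of the entropy production}\label{s5}

In this section we assume that $G\to\infty$ and reach a contradiction. Take $K_0$ from Corollary \ref{C1}, and fix $\delta>0$ with $(1+\delta)^{K_0}<2$.

\begin{lemma}\label{L9}
Let $Y$ be large and $G(Y)\le Y^{K_0}$. If $j=-1$, assume also that $G(Y)\ge Y^{1/10}$. Then $G((1+\delta)Y)\ge2G(Y)$.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence $Y\to\infty$. By \eqref{ngrow}, Lemma \ref{L8} applies with $I=[Y,(1+\delta)Y]$ and $\Gamma=G(Y)$. If $j=-1$, then $\theta\le0$. This gives $\Gamma\lesssim\log Y$, a contradiction.

Let $j\ge0$. At the fluid point, $\Gamma\lesssim\theta\lesssim(n\Gamma/Y)^{1/2}$, so $n/G\gtrsim Y$ there. Fix $y_*\ge1$ with $G(y_*)\ge1$. Let $\ell$ be the maximum of $n/G$ on $[y_*,(1+\delta)Y]$, attained at $y_0$. By \eqref{ngrow}, $\ell\asymp y_0\asymp Y$. Put $n_0=n(y_0)$ and $G_0=G(y_0)$, so that $G_0\to\infty$.

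For a small fixed $\eta$, the interval $J=[y_0-\eta\ell,y_0]$ is a window, because $|J|\int_JD\le\eta\ell G_0=\eta n_0$. By maximality,
\begin{equation}\label{rec}
G\ge n/\ell\ge G_0/2\qquad\text{on }J .
\end{equation}
The regular points of $J$ with $D\le G_0Y^{-1/2}$ are fluid points. They fill a fixed fraction of $J$ and meet every subinterval of length $Y^{3/4}$. At these points,
\[
G=\theta-5j\log n+o(G_0).
\]
Hence $\theta\gtrsim G_0$, and so $D\gtrsim G_0^2/n\gtrsim G_0/\ell$.

Choose two of these points, $y_-$ and $y_+$, within $Y^{3/4}$ of the left and right ends of $J$. Integrating the lower bound on $D$ gives $G(y_-)\le(1-c)G_0$. By \eqref{rec}, the ratio $\lambda=n(y_-)/n_0$ satisfies
\begin{equation}\label{lam}
\tfrac12\le\lambda\le1-c,\qquad G(y_+)-G(y_-)\le(1-\lambda)G_0 .
\end{equation}
By \eqref{var}, $n(y_+)=(1+o(1))n_0$. So \eqref{rec} gives $\theta(y_+)\ge(1-o(1))G_0$.

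We claim that $\theta(y_-)=(\lambda^2+o(1))\theta(y_+)$. For $j=0$ this is Lemma \ref{L7}(i). For $j=1$ it follows from Lemma \ref{L7}(ii), because $n|u_\perp|\to\infty$ while $u_\perp$ changes by $O(1/n)$. Since $\log n$ changes by $O(1)$, we obtain
\[
G(y_+)-G(y_-)\ge(1-\lambda^2-o(1))G_0 .
\]
This contradicts \eqref{lam}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
Let $Y$ be large and $Y_i=(1+\delta)^iY$. Suppose that $j\ge0$, or that $j=-1$ and $G(Y)\ge Y^{1/10}$. In the second case, Lemma \ref{L9} shows that $G(Y_i)\ge Y_i^{1/10}$ for all $i$.

In both cases the ratio $G(Y_i)/Y_i^{K_0}$ grows by a fixed factor whenever it is at most $1$. It never drops by more than half. Hence $G\gtrsim y^{K_0}$ for large $y$, contrary to Corollary \ref{C1}.

There remains the case in which $j=-1$ and $G\le y^{1/10}$ for all large $y$. Apply Lemma \ref{L8} with $\Gamma=G(Y)$. Every interval $I\subset[Y,2Y]$ with $|I|\ge Y^{3/4}$ then contains a point where
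\begin{equation}\label{mar}
5\log n-C\sqrt{nD}\le G\le5\log n+C,\qquad\frac1n\lesssim D\lesssim\frac1{|I|}\int_ID .
\end{equation}
With \eqref{ngrow}, this gives $G\lesssim\log y$ and $n\lesssim y\log y$. So one of the dyadic intervals $[Y',2Y']\subset[Y^{0.9},Y]$ has $\int D\lesssim1$. Applying \eqref{mar} to that interval, we find a point with $n\gtrsim Y^{0.9}$ and $nD\lesssim\log Y$. Therefore $G(Y)\ge4.4\log Y$ for all large $Y$.

By \eqref{mar} again, each subinterval of $[Y,2Y]$ of length $Y^{3/4}$ contains a point with $n\gtrsim Y^{0.88}$. By \eqref{var}, this bound holds on the whole subinterval. Thus $\rho\ge n^2\gtrsim y^{1.76}$, which contradicts \eqref{len}. \qed

\section{Asymptotic states and decay rates}\label{s6}

We now know that $\int_0^\infty D\,dy<\infty$. We first identify the two alternatives of Theorem \ref{T3}.

\begin{lemma}\label{L10}
If $j=0$, then $H\to0$. For every $j$, one of the following holds as $y\to\infty$.
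\begin{enumerate}
\item[(a)] $|\xi(F-M_\infty)|_0\to0$ for a Maxwellian $M_\infty$ with the same fluxes as $F$.
\item[(b)] $j=0$, $\tau=0$, $E<0$, $n\asymp1/y$ and $0\le H\lesssim y^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The case $j\ne0$.} Suppose that $n\to\infty$. Lemma \ref{L8}, with $I=[Y,2Y]$ and $\Gamma=\min_In$, gives a point with $nD\gtrsim1$ and $D=o(1/Y)$. This contradicts \eqref{ngrow}. So $n$ is bounded along some sequence $y_i\to\infty$.

Take any such sequence. Within distance $1$ of $y_i$ there is a warm point with $D\to0$ and $R_4\lesssim1$. There $\rho\asymp N\asymp1$, by \eqref{var}, \eqref{Nn} and Lemma \ref{L5}, and $|u|\lesssim1$. By Theorem \ref{T1} and \eqref{var}, a subsequence of $\xi F(y_i)$ converges in $L^1$ to $\xi M$, where $M$ has the fluxes of $F$.

There are at most two such $M$. So at late times the continuous curve $\xi F(y)$ cannot cross a given small sphere around its limit point. This proves (a).

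\emph{The case $j=0$.} Suppose that $G\to G_\infty\ne0$. Lemma \ref{L8} with $\Gamma=1$ gives fluid points with $D\to0$ and $\theta\to G_\infty$. By Lemma \ref{L7}(i), $n$ is bounded at these points. Then $|\theta|\lesssim\sqrt{nD}\to0$, a contradiction. Hence $H(y)=\int_y^\infty D$.

Suppose that $H$ decays faster than every power. Since $1/n$ is polynomially bounded, $\sqrt{D/n}+D/n$ is integrable. By \eqref{Nn}, $\log n$ converges, and $\xi F$ converges in $L^1$. The intervals $[Y/2,2Y]$ are windows with $n_0\asymp1$. At their fluid points $\rho\asymp w\asymp1$, and $u_\perp$ is bounded because $\xi F$ converges. Theorem \ref{T1} now gives (a).

Otherwise $H(2Y)\ge Y^{-K}$ for some $K$ and a sequence $Y\to\infty$. Then $[Y,2Y]$ contains an interval, of length at least $cY/\log Y$, on which $H$ varies by at most a factor $2$. Apply Lemma \ref{L8} to it, with $\Gamma=\min H$. We obtain $\tau=0$, $E<0$, and a point $y_0\asymp Y$ at which
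\begin{equation}\label{Hn}
H=(\tfrac\pi4+o(1))|E|n^2 .
\end{equation}
Since $|\theta|\lesssim\sqrt{nD}$, we also have $n(y_0)\lesssim\sqrt{D/n}\lesssim Y^{-5/16}$.

We continue by induction. Suppose that \eqref{Hn} holds at $y_i$, and that $n_i=n(y_i)\le y_i^{-1/4}$. For a small fixed $\eta$, the interval $[y_i,y_i+\eta/n_i]$ is a window with $Y=y_i$. Its regular points with $D\le Cn_i^3$ fill a fixed fraction of each of its quarters. By Lemma \ref{L7}, they satisfy \eqref{Hn} and $D\gtrsim n_i^3$.

Choose $y_{i+1}$ among them in the third quarter. Then $H(y_{i+1})\le(1-c)H(y_i)$, and so $n_i/2\le n_{i+1}\le(1-c')n_i$. It follows that $y_{i+1}\le y_0+C/n_{i+1}$. Hence $n_{i+1}\le y_{i+1}^{-1/4}$, if $y_0$ was large, and the induction closes. As $i\to\infty$ we have $y_i\asymp1/n_i$, and (b) follows.
\end{proof}

The norm $|\xi\,\cdot\,|_0$ does not see particles with small $\xi$. The next lemma controls them.

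\begin{lemma}\label{L11}
Fix $k\ge2$, $C_0>0$ and a compact set of Maxwellians. There is $\eps>0$ with the following property. Suppose that on $[y_0-2,y_0+2]$, for some $M$ in this set,
\[
\sup|\xi(F-M)|_0+\int D\le\eps,\qquad\sup\int\xi^2\jv^kF+\int R_k\le C_0 .
\]
Then $\rho\asymp1$ and $|F|_k\lesssim1$ on $[y_0-1,y_0+1]$. Moreover, for $0<\delta<1$,
\begin{equation}\label{graz}
|F(y_0)-M|_k\le\delta^{-1}|\xi(F(y_0)-M)|_k+C\delta\sup_{|y-y_0|\le1}|F(y)-M|_k .
\end{equation}
\end{lemma}

\begin{proof}
At each $y$, we have $F\asymp1$ on a subset of $\{|v-2e_1|\le1\}$ whose measure is bounded below. Hence $\nu_F\ge c$ and $\rho\ge c$. The integral of $aF$ over this subset is at least $c(1+|u|)$. By \eqref{Nn} and \eqref{ent}, it follows that $N+|u|+|\log\Lambda|\lesssim1+D$. Thus $\log\rho\le C(1+D)$. For a suitable constant $L$ this gives
\begin{equation}\label{rlog}
\int_{\{\rho>L\}}\rho\log\rho\,dx\lesssim\int D\,dy\le\eps .
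\end{equation}
We can also choose a point in each of the two outer unit intervals at which $D\le1$ and $R_k\lesssim1$, and hence $|F|_k\lesssim1$. Let $x_\pm$ be their positions, and let $S=\sup_{[x_-,x_+]}|F|_k$. This is finite by (H2).

Since $\xi'$ has density $1/r$ on its range,
\begin{equation}\label{marg}
\sup_\xi\int\jv^k|Q^+(f_1,f_2)|\,dv_\perp\lesssim|f_1|_k|f_2|_0+|f_1|_0|f_2|_k .
\end{equation}
For $|\xi|\le\delta$, integrate \eqref{B} from $x_-$ or $x_+$, according to the sign of $\xi$. For $|\xi|>\delta$, use the bound on $\int\xi^2\jv^kF$. This gives
\[
S\le C\delta^{-2}+CS\sup_x\int_{x_-}^{x_+}\rho(x')\,\Xi(x-x')\,dx',\qquad\Xi(t)=\int_0^\delta e^{-c|t|/\xi}\,\frac{d\xi}\xi .
\]
We have $\Xi(t)\le e^{-c|t|/\delta}\log(1+\delta/c|t|)$ and
\[
\rho\,\Xi\le L\Xi+\Xi e^{\Xi/2}+2\,\mathbf 1_{\{\rho>L\}}\rho\log\rho .
\]
By \eqref{rlog}, the supremum above is $O(\delta+\eps)$. Taking $\delta$ and $\eps$ small gives $S\lesssim1$.

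Finally,
\[
\xi\partial_x(F-M)+\nu_F(F-M)=Q^+(F,F)-Q^+(M,M)-(\nu_F-\nu_M)M .
\]
By \eqref{marg}, the $\jv^k$-weighted $\xi$-marginal of the modulus of the right side is $O(|F-M|_k)$. Integrating from $y_0\pm1$ for $|\xi|\le\delta$ gives \eqref{graz}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}, case (a).}
Assume case (a) of Lemma \ref{L10}. The moment bounds required in Lemma \ref{L11} follow from \eqref{unif} if $j\ne0$, and from Lemma \ref{L6} if $j=0$. So all moments of $F$ are bounded, $x\asymp y$, and $|F-M_\infty|_k\to0$ for all $k$.

For large $y$ we can choose a Maxwellian $M(y)\to M_\infty$ with $\|\sqrt F-\sqrt{M(y)}\|_1^2\lesssim D$. Indeed, take $M_\infty$ if $D\ge\|\sqrt F-\sqrt{M_\infty}\|_1^2$, and use Theorem \ref{T1} otherwise.

Write $M_\lambda=\exp(\lambda\cdot(1,v,|v|^2))$, $M(y)=M_{\lambda(y)}$ and $M_\infty=M_{\lambda_\infty}$. Then
\[
H=\int\xi h(F|M_\lambda)+\Psi(\lambda),\qquad\Psi(\lambda)=\lambda\cdot(j,P,\tau,E)+j-\int\xi M_\lambda .
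\]
The gradient of $\Psi$ is the difference between the fluxes of $F$ and those of $M_\lambda$. So it vanishes at $\lambda_\infty$, and it is $O(\sqrt D)$ at $\lambda(y)$. The nullity of the Hessian at $\lambda_\infty$ is the number of zeros among the Euler characteristic speeds $u_1,u_1,u_1,u_1\pm\sqrt{5T/3}$. There are three cases.
\begin{enumerate}
\item[(1)] If $j\ne0$ and $M_\infty$ is not sonic, the critical point is nondegenerate.
\item[(2)] If $j=0$, it lies on the three-dimensional critical manifold $\{u_1=0,\ \rho T=1\}$. The Hessian has rank two, so this manifold is nondegenerate.
\item[(3)] If $M_\infty$ is sonic, the nullity is one. The root of \eqref{RH} is exactly double, so in suitable coordinates $\Psi-\Psi(\lambda_\infty)$ is a nondegenerate quadratic form in four variables plus the cube of the fifth.
\end{enumerate}
Thus $|\Psi-\Psi(\lambda_\infty)|\lesssim|\nabla\Psi|^{2p}$ near $\lambda_\infty$, with $p=1$ in the first two cases and $p=\frac34$ in the third. Put $\bar H(y)=\int_y^\infty D$. By \eqref{hb}, $H\to\Psi(\lambda_\infty)$ and
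\begin{equation}\label{Loj}
\bar H\lesssim D^p+\|\sqrt F-\sqrt{M(y)}\|_3^2 .
\end{equation}
(Where $D>\eps_0N$ this is trivial, since $\bar H$ is bounded.)

In the sonic case, the last term is $O(D^{3/4})$ by interpolation. Then $\bar H'\le-c\bar H^{4/3}$, and so $\bar H\lesssim y^{-3}$.

In the other cases we must avoid the loss from interpolation. Fix $M$ near $M_\infty$, and write $F=M(1+f)$ and $g=\sqrt F-\sqrt M$. Let $\zeta(t)=\sqrt{1+t^2}-1$, with derivative $\dot\zeta$. Then $M\zeta(f)\asymp g^2$, and
\[
|\dot\zeta(t)|\le\min(1,|t|),\qquad t\dot\zeta(t)\ge\zeta(t),\qquad|\dot\zeta(t)|\,|s|\le\tfrac18\zeta(t)+C_1\zeta(s).
\]
Put $\omega=\jv^k$ and $Z=\int\xi\omega M\zeta(f)$. Then
\[
\rho Z'=\iiint rMM_*\,\omega\,\dot\zeta(f)\,\big\{(f'+f'_*-f)+(f'f'_*-f_*-ff_*)\big\}.
\]
The second group of terms contributes $O(|F-M|_{k+1}^2)$. This is $O(\|g\|_0^2)$, because the moments of $F$ are bounded. The first group contributes at most
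\[
\int M\zeta(f)\Big(-\tfrac34\omega\nu_M+C_1\iint rM_*(\omega'+\omega'_*)\,d\sigma\,dv_*\Big)dv .
\]
As $|v|\to\infty$, the inner integral is $(\frac4{k+2}+o(1))\omega\nu_M$. For a fixed large $k$ we therefore have
\[
Z'\le-c\|g\|_{k+1}^2+C\|g\|_0^2,\qquad|Z|\lesssim\|g\|_{k+1}^2 .
\]
Multiply by $e^{-2\kappa|y-y_0|}$, with $\kappa$ small, and integrate over a fixed half-line $y\ge y_*$. This gives
\begin{equation}\label{hub}
\int e^{-2\kappa|y-y_0|}\|g\|_3^2\lesssim e^{-2\kappa y_0}+\int e^{-2\kappa|y-y_0|}\|g\|_0^2 .
\end{equation}

Given a large $Y$, choose $y_0\in[Y-1,Y]$ with $D(y_0)\le\int_{Y-1}^YD$, and take $M=M(y_0)$. By \eqref{Nn},
\[
|\lambda(y)-\lambda(y_0)|\lesssim|\xi(M(y)-M(y_0))|_0\lesssim\sqrt{D(y)}+\sqrt{D(y_0)}+\Big|\int_{y_0}^y\sqrt D\Big| .
\]
The same expression bounds $\|g(y)\|_0$. Integrating \eqref{Loj} over $[Y-1,Y]$ and using \eqref{hub}, we obtain
\[
\bar H(Y)\lesssim e^{-\kappa Y}+\int_0^\infty e^{-\kappa|y-Y|}D(y)\,dy .
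\]
After enlarging the constant, this holds for all $Y\ge0$. Let $W(y)=\min(e^{\eps y},L)$ with $\eps\le\kappa/2$. Multiplying by $W'(Y)$ and integrating gives $\int WD\lesssim1+\eps\int WD$. Take $\eps$ small and let $L\to\infty$. It follows that $\bar H$ decays exponentially.

Finally, the Cauchy--Schwarz inequality and the moment bounds give $|\xi\partial_yF|_k\lesssim\sqrt D$. Hence
\[
|\xi(F-M_\infty)|_k\lesssim\int_y^\infty\sqrt D .
\]
The right side is $O(1/y)$ in the sonic case and $O(e^{-cy})$ otherwise. Iterating \eqref{graz}, with $\delta$ small and fixed, gives the same rates for $|F-M_\infty|_k$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T3}, case (b).}
Assume case (b) of Lemma \ref{L10}. For a small fixed $\eta$, the intervals $[(1-\eta)y,(1+\eta)y]$ with $y\asymp Y$ are windows. Let $b$ be the value of $u_\perp$ at a fluid point in $[Y,2Y]$. Put $F^Y(t)=F^{Y,b}(Yt)$ for $1\le t\le2$. This function has fluxes $(0,1,0,E/Y)$, and its entropy production satisfies $\int_1^2D^Y\,dt\lesssim Y^{-2}$.

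By Lemma \ref{L6}, Theorem \ref{T1} and \eqref{var}, Lemma \ref{L11} applies to $F^{Y,b}$ around each point of $[Y,2Y]$, with $\eps\to0$. So all moments of $F^Y$ are bounded. By \eqref{Nn}, $\xi F^Y$ is equicontinuous in $t$ with values in $L^1$. Using \eqref{graz}, we find a subsequence along which $|F^Y(t)-M(t)|_k\to0$, uniformly in $t$, for every $k$. Here $M(t)$ is a Maxwellian with $u_1=0$ and $\rho T=1$.

As in case (a), write $\sqrt{F^Y}=\sqrt{M^Y}+g$, with $M^Y\to M$ and $\|g\|_1^2\lesssim D^Y$. Then $Yg$ is bounded in $L^2(\jv\,dv\,dt)$. Along a subsequence, $2Y\sqrt{M^Y}g$ converges weakly to a function $\varphi$. By interpolation, $Y\int\|g\|_3^2\,dt\to0$. So the quadratic terms in $\xi\partial_tF^Y=YQ(F^Y,F^Y)/\rho$ vanish in the limit, and
\begin{equation}\label{CE}
\rho\,\xi\partial_tM=\mathcal L_M\varphi,
\end{equation}
where $\mathcal L_M$ is the linearization of $Q$ at $M$.

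The parameters of $M^Y$ satisfy $u_1=O(\|g\|_1)$ and $\rho T=1+O(\|g\|_1)$. With these parameters,
\[
\int(\xi-u_1)(|v-u|^2-5T)F^Y=\frac EY-2u_1+2u_1\rho T+O(\|g\|_1^2)=\frac EY+O(\|g\|_1^2).
\]
The same moment of $M^Y$ is zero. In the limit, therefore, $\int\xi(|v-u|^2-5T)\varphi=E$.

On the other hand, we may solve \eqref{CE} for $\varphi$ modulo the kernel of $\mathcal L_M$. The kernel does not contribute to this moment. Neither does the term in $\partial_tu_\perp$, by parity. By the definition of $\kappa_1$ and scaling,
\[
\tfrac12E=-\kappa_1\sqrt T\,\rho\,\partial_tT,\qquad\text{that is,}\qquad\partial_t\sqrt T=\frac{|E|}{4\kappa_1}.
\]
This holds for every subsequential limit. So the original solution satisfies
\[
\sqrt{T(Yt)}-\sqrt{T(Y)}=\frac{|E|}{4\kappa_1}Y(t-1)+o(Y)
\]
uniformly for $1\le t\le2$. Hence $\sqrt T\sim|E|y/4\kappa_1$. Since $\rho T\to1$ and $dx=dy/\rho$, we get $T^{3/2}\sim3|E|x/4\kappa_1$. This relation is unchanged by the normalization of Section \ref{s3}. Convergence to the Gaussian follows from that of $F^Y$.

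In this case $\mu_3^-\asymp y$. By Lemma \ref{L2}, this requires $\alpha\le1$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T4}.}
Apply the preceding results to $F$ and to its reflection in $(x,\xi)$. If $H$ has the same limit at both ends, then $D\equiv0$. In that case $F$ is independent of $x$, and it is a Maxwellian by (F3). By Lemma \ref{L10}, this always happens when $j=0$.

If $j\ne0$, Theorem \ref{T3} gives limits $M_\pm$ with the same fluxes, and $H\to H(M_\pm)$. For a nonconstant solution these limits differ. So they are the two distinct roots of \eqref{RH}, and neither is sonic. The convergence is therefore exponential at both ends. Since $H$ decreases in $x$, the specific entropy is larger downstream. Hence the upstream state is the supersonic one. \qed

\end{document}
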